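\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\h}{\hbar}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\bj}{\mathbf j}
\newcommand{\bn}{\mathbf n}
\newcommand{\hit}{\mathrm{hit}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
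\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\fr}{fr}

\begin{document}

\title{Entropy of quantum limits in Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every semiclassical measure of the Dirichlet Laplacian in a planar Sinai billiard has Kolmogorov--Sinai entropy at least half its Lyapunov exponent. The horizon may be finite or infinite, and nothing is assumed about grazing trajectories. It follows that eigenfunctions cannot concentrate on unstable periodic orbits, and that a quantum limit of zero entropy must be carried by bouncing ball trajectories. The main step is a hyperbolic dispersive estimate which survives arbitrarily many diffractions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivations}
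On a closed manifold with Anosov geodesic flow, the limit measures of Laplace eigenfunctions have positive Kolmogorov--Sinai entropy. This is a theorem of Anantharaman \cite{An}. Explicit bounds were given in \cite{AN,AKN}, together with the conjecture that the entropy is at least half the sum of the positive Lyapunov exponents. Rivi\`ere proved the conjecture for Anosov surfaces and for nonpositively curved surfaces \cite{Riv1,Riv2}. Gutkin treated certain quantized interval maps \cite{Gut}, and Anantharaman and Silberman obtained entropy bounds on locally symmetric spaces of any rank \cite{AS}. A recent survey is \cite{Non2}.

None of these results allows a boundary, although it is in billiards that eigenfunctions were first seen to be enhanced, or ``scarred'', along unstable periodic orbits \cite{Hel}. Billiards are named as a distant goal in \cite{AS}, but are not studied there. Rivi\`ere asks for an entropy bound in ergodic billiards in \cite[\S1.1]{Riv2}, and Nonnenmacher records the expectation that the entropy bound extends to them in \cite[\S3.4]{Non1}. We settle this question for planar Sinai billiards.

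For these billiards, almost all eigenfunctions are known to equidistribute \cite{GL,ZZ}. On a torus with one obstacle, every eigenfunction has a definite mass near the obstacle \cite{BZ2}. An eigenfunction of frequency $\lambda$ has mass at least $c/\log\lambda$ outside a small neighbourhood of a hyperbolic periodic orbit with transversal reflections \cite{BZ1,Chr}. This last estimate is local, and local arguments cannot remove the logarithm \cite{CdVP}. To our knowledge, it was not known for any Sinai billiard whether a sequence of eigenfunctions can put all its limiting mass on one unstable periodic orbit.

Let $\Gamma\subset\R^2$ be a lattice. Let $(D_j)$ be a nonempty, locally finite, $\Gamma$-invariant family of pairwise disjoint compact convex sets, whose boundaries are $C^\infty$ curves of positive curvature. We call them the \emph{obstacles}. The billiard table is $\Omega=(\R^2\setminus\bigcup D_j)/\Gamma$. The phase space $X$ is $\overline\Omega\times S^1$, with incoming and outgoing vectors identified at the boundary. The billiard flow $\Phi^t$ is a continuous flow on the compact space $X$. A ray tangent to an obstacle goes straight on, and the word \emph{reflection} always means a transversal one.

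\subsection{Semiclassical limit}
Consider a sequence of eigenfunctions
\[
-\h^2\Delta u=u\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0,\qquad \|u\|_{L^2(\Omega)}=1,\qquad \h\to0,
\]
extended by zero to the torus. Along a subsequence, $\la\Op(a)u,u\ra$ converges to $\int a\,d\mu$ for every smooth compactly supported $a$ on the cotangent bundle. The limit $\mu$ is called a \emph{semiclassical measure}, or quantum limit. We use the following form of propagation of singularities \cite{GL,BL}, see also \cite[\S4]{GSW}: \emph{$\mu$ is a probability measure on $\overline\Omega\times S^1$, and its image in $X$ is $\Phi^t$-invariant.} In particular $\mu$ gives no mass to the boundary, and we regard it as a measure on $X$.

\subsection{Entropy bounds}
To a trajectory segment $\gamma$ we attach the ordered product $M(\gamma)$ of the matrices
\begin{equation}\label{e:matrices}
\begin{pmatrix}1&l\\0&1\end{pmatrix}\ \text{for each flight of length $l$},\qquad
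\begin{pmatrix}1&0\\ \frac{2}{\rho\sin\vartheta}&1\end{pmatrix}\ \text{for each reflection}.
\end{equation}
Here $\rho$ is the radius of curvature, and $\vartheta\in(0,\pi)$ is the angle between the ray and the boundary. A tangency contributes no factor. Up to sign, $M(\gamma)$ is the linearized flow in the \emph{Jacobi coordinates} (transverse displacement, angle) \cite[Ch.~3]{CM}. Let $M_t(\xi)$ be the matrix of the trajectory of $\xi\in X$ over the time interval $(0,t]$. The Lyapunov exponent of an invariant probability measure is
\[
\chi(\mu)=\lim_{t\to\infty}\frac1t\int\log\|M_t\|\,d\mu\in[0,+\infty].
\]
We write $h_{KS}(\mu)$ for the entropy of $\mu$ with respect to $\Phi^1$.

\begin{thm}\label{t:main}
Let $\mu$ be a semiclassical measure of $\Omega$. Then $\chi(\mu)$ is finite, and
\begin{equation}\label{e:main}
h_{KS}(\mu)\ge\tfrac12\,\chi(\mu).
\end{equation}
\end{thm}

The constant $\frac12$ is the conjectured one, and it is attained for quantum cat maps \cite{FND}. The table may have corridors and grazing periodic orbits, and $\mu$ may charge them.

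\subsection{Application: absence of strong scars}
Let $\rho_{\max}$ be the largest radius of curvature of the obstacles, and $l_{\min}$ the least distance between two of them. Let $\fr(\mu)$ be the $\mu$-average number of reflections per unit time.

\begin{cor}\label{c:positive}
Every semiclassical measure satisfies
\[
h_{KS}(\mu)\ge\tfrac12\fr(\mu)\log(1+2l_{\min}/\rho_{\max}).
\]
Thus a semiclassical measure of zero entropy is carried by trajectories without reflections. If every line meets the interior of an obstacle, then the entropy of semiclassical measures is bounded below by a positive constant.
\end{cor}

Trajectories without reflections are the bouncing ball trajectories of the table. Measures on them are compatible with \eqref{e:main}, as one should expect \cite{Has,LZ}. For all other periodic orbits we remove the logarithm from the estimate recalled above.

\begin{cor}\label{c:scar}
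Let $Y\subset\overline\Omega$ be the union of finitely many periodic trajectories, each having at least one reflection. There is $c>0$ such that every Dirichlet eigenfunction satisfies
\[
\int_{\dist(x,Y)>c}|u|^2\,dx\ge c\int_\Omega|u|^2\,dx .
\]
\end{cor}

\begin{rem}
By odd reflection, the results apply to a rectangle with obstacles in its interior, for instance to the square with a disc removed. Only reflections on the obstacles are then counted. We do not treat focusing boundaries such as the stadium, obstacles with corners, or higher dimensions.
\end{rem}

\subsection{Hyperbolic dispersive estimate}
In Section \ref{s:transfer} we assemble the scattering matrices of the obstacles into a quantum collision map $T_0$. Up to errors $O(\h^{1/2})$, it is a contraction, and each eigenfunction provides a fixed vector. Given a real function $q\in C(X)$, we define $T_\zeta$ by weighting each flight with $\exp(\zeta\int q)$, the integrals being smoothed with accuracy $\eps$. We say that $q$ has \emph{negative pressure} if the sum over itineraries of $e^{\int q}$, divided by the square root of the expansion, decays exponentially with the length (Definition \ref{d:pressure}).

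\begin{thm}\label{t:disp}
Assume that $q$ has negative pressure, and that $\eps$ is small enough in terms of $q$. For every $\zeta$ with $\Re\zeta=1$ there are $C,c,\h_0>0$ such that
\[
\|T_\zeta^n\|\le C\h^{-5/2}e^{-cn}\qquad\text{for all } n\ge0 \text{ and } \h<\h_0 .
\]
\end{thm}

Estimates of this kind go back to Ikawa \cite{Ika}, and to \cite{An,NZ} for smooth flows. The works on obstacles \cite{Ika,NSZ,Vac} assume a no-eclipse condition, which keeps trapped rays away from tangencies. On a compact table this is impossible. A wave may be diffracted a number of times proportional to $n$, and we cannot afford to lose a power of $\h$ each time.

Our argument resembles the way in which Anantharaman and Silberman \cite{AS} handle slowly expanding directions. Where the WKB method brings no gain, they cut the operator into pieces of size about $\h^{1/2}$, and they sum these by almost orthogonality. We work at the same scale for the grazing rays and for the neutral flights in corridors. The rays for which geometric optics fails form a band thinner than $\h^{1/2}$, and on this band we use only an $L^2$ bound. A diverging wave front crosses the band in a bounded number of boxes of side $\h^{1/2}$. Whatever leaves the band forms a diverging front again. Hence a diffraction costs only a bounded factor. To iterate this, we use a Schur test along monotone chains of boxes, whereas \cite{AS} uses the Cotlar--Stein lemma. An estimate for diffraction by many knife edges then shows that the bounded factors do not accumulate exponentially.

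We borrow several ideas. Quantum Poincar\'e maps appear in \cite{Bog,NSZ}. Proposition \ref{p:S} is a crude form of the results of Majda \cite{Maj} and Melrose--Taylor \cite{MT}, which we prove directly. The chain norm imitates the norms of Demers--Zhang \cite{DeZ}, and rests on the usual invariant cones \cite{Woj,CM}. The contour rotation in Lemma \ref{l:knife} is used in radio propagation \cite{Vog}. Finally, we pass from dispersion to entropy by complex interpolation of a long product, in the manner of Sutter--Berta--Tomamichel \cite{SBT}. This takes the place of the entropic uncertainty principle of \cite{AN}, and it requires no long-time Egorov theorem.

\section{Background and notation regarding dispersing billiards}

\subsection{Jacobi fields}
Let $J(\gamma)$ and $B(\gamma)$ be the upper left and upper right entries of $M(\gamma)$, and let $J_t,B_t$ be those of $M_t$. The matrices \eqref{e:matrices} have nonnegative entries and unit diagonal. Hence, when $\gamma$ is cut into two pieces,
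\begin{equation}\label{e:super}
J(\gamma)\ge J(\gamma_1)J(\gamma_2)\ge1 .
\end{equation}
If $\gamma$ continues for a length $l$ after a reflection at angle $\vartheta$, then
\begin{equation}\label{e:kick}
J(\gamma)\ge1+\frac{2l}{\rho_{\max}\sin\vartheta}.
\end{equation}
The Wronskian identity gives $B_t=J_t\int_0^tJ_s^{-2}ds$. So, if the first flight has length $l_0$,
\begin{equation}\label{e:BJ}
l_0J(\gamma)\le B(\gamma)\le|\gamma|J(\gamma).
\end{equation}
Multiplying out, $B_{t+2}$ is at least the sum of the entries of $M_t\circ\Phi^1$. It follows that
\begin{equation}\label{e:chiJ}
\chi(\mu)=\lim_{t\to\infty}\frac1t\int\log J_t\,d\mu .
\end{equation}

\subsection{Itineraries}
Tile the plane by the translates of a half-open fundamental parallelogram. The \emph{itinerary} of a segment in the plane consists of its initial tile, the list of obstacles on which it reflects, and its final tile. Itineraries are taken modulo $\Gamma$.

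\begin{definition}\label{d:pressure}
A real function $q\in C(X)$ has \emph{negative pressure} if, for some $C,c>0$ and all $t\ge0$,
\[
Z_t(q):=\sum_{w}\sup\Big\{e^{\int_\gamma q}J(\gamma)^{-1/2}:\ \gamma\text{ has itinerary }w,\ t\le|\gamma|\le t+1\Big\}\le Ce^{-ct}.
\]
\end{definition}

Empty suprema are zero. Changing the tiling changes $Z_t$ by a bounded factor.

\subsection{Lines and stations}\label{s:stations}
Write $\om=(\cos\theta,\sin\theta)$ and $\om^\perp=\partial_\theta\om$. We identify $z=(\theta,b)\in\LL:=T^*S^1$ with the line $\{x:-x\cdot\om^\perp=b\}$, oriented by $\om$.

The lines which miss all obstacles fill finitely many strips modulo $\Gamma$, since an irrational line or a long closed geodesic of the torus meets an obstacle. We treat the directions of these strips one at a time. Across each strip that is still open we lay a segment, $\Gamma$-periodically, keeping all segments and obstacles disjoint. These segments are transparent, and serve only to record the passage of rays. We add them to the family $(D_j)$, and call all members of the enlarged family \emph{stations}. Every line now meets a station.

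Fix $\eps_0>0$ such that distinct stations are more than $10\eps_0$ apart. Let $V_j$ be the open $\eps_0$-neighbourhood of $D_j$. By compactness, every sufficiently long segment passes within $\eps_0/2$ of a station.

\section{Quantization and wave packets}\label{s:quant}

We collect standard material, for which we refer to \cite{Zw,DZ,CR}. We use a quantization $\Op$ which is self-adjoint on real symbols.

\subsection{Plane waves}
For $f\in L^2(S^1)$, a function or measure $g$ on $\R^2$, and an amplitude $a(x,\theta)$, put
\[
Ef(x)=\frac1{\sqrt{2\pi\h}}\int e^{ix\cdot\om/\h}f(\theta)\,d\theta,\qquad
E_a^*g(\theta)=\frac1{\sqrt{2\pi\h}}\int e^{-ix\cdot\om/\h}a(x,\theta)g(x)\,dx .
\]
Thus $E^*=E_1^*$. For smooth compactly supported $a$, the operators $E^*\Op(a)E$ and $E_a^*E$ are pseudodifferential on $S^1$. Their principal symbol at $z$ is the integral of $a$ along the oriented line $z$. Consequently $E$ is bounded into $L^2_{\rm loc}$, and $(x,\om)\in\WF(Ef)$ exactly when the corresponding line is in $\WF(f)$. If $f$ has defect measure $\nu$, then $Ef$ has defect measure $\nu\otimes dt$, where $dt$ is length along lines.

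Let $P_0=-\h^2\Delta-1$ on $\R^2$, and $G_\pm=(P_0\mp i0)^{-1}$. Stone's formula reads
\begin{equation}\label{e:stone}
G_+-G_-=\frac{i}{2\h}EE^* .
\end{equation}
Let $g$ be compactly supported and polynomially bounded in $\h^{-1}$. Outside $\supp g$, the set $\WF(G_+g)$ lies on the forward rays issued from $\WF(g)$, and $\WF(G_-g)$ lies on the backward rays.

\subsection{Wave packets}
For $z=(\theta_0,b_0)$, define an isometry $\mathsf Z_z:L^2(S^1)\to L^2(\R)$ by
\[
\mathsf Z_zf(x)=\h^{1/4}e^{-ib_0x/\sqrt\h}f(\theta_0+\sqrt\h\,x)\,1_{|x|<\pi/\sqrt\h}.
\]
A \emph{packet at $z$} is a function $\mathsf Z_z^*F+O(\h^\infty)$, with $F$ in a bounded subset of the Schwartz space. Let $\varphi_z$ be the packet obtained from $\mathsf g=\pi^{-1/4}e^{-x^2/2}$, cut off smoothly to $|x|<\h^{-1/2}$ and normalized. Plancherel's formula gives
\begin{equation}\label{e:resol}
f=\int_\LL\la f,\varphi_z\ra\varphi_z\,\frac{dz}{2\pi\h}.
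\end{equation}

Let $\cU$ be a compactly microlocalized Fourier integral operator, with canonical transformation $\kappa$ and principal symbol $a$. It maps packets at $z$ to packets at $\kappa z$. If $z_\h\to z$, then along a subsequence
\begin{equation}\label{e:blowup}
\mathsf Z_{\kappa z_\h}\,\cU\,\mathsf Z_{z_\h}^*\longrightarrow c\,\widehat{d\kappa(z)}\quad\text{strongly},\qquad|c|=|a(z)| .
\end{equation}
Here $\widehat M$ is a metaplectic operator associated with $M\in SL_2(\R)$. Let $\mathsf g_y$ be the phase space translate of $\mathsf g$ by $y\in\R^2$. Integrating the product of the two Wigner functions, one finds
\begin{equation}\label{e:gauss}
|\la\widehat M\mathsf g,\mathsf g_y\ra|\le\exp\big(-\tfrac12\,y\cdot(I+MM^t)^{-1}y\big)=\exp\big(-\tfrac12\dist((0,y),\gr M)^2\big).
\end{equation}

For a point $Z$ and a subset $\Lambda$ of $\LL$ or of $\LL^2$, we write
\[
[Z]_\Lambda=1+\h^{-1/2}\min\big(1,\dist(Z,\Lambda)\big).
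\]
A bound by $[Z]_\Lambda^{-N}$ absorbs errors $O(\h^\infty)$.

\section{The WKB Ansatz near one obstacle}\label{s:WKB}

\subsection{Goal of this section}
Fix an obstacle $D$, with outward normal $\bn$, and forget the others. For $f\in L^2(S^1)$, let $u_f$ be the solution of $P_0u_f=0$ outside $D$ which vanishes on $\partial D$ and for which $u_f-Ef$ is outgoing. Extend it by zero, and let $\psi$ be the measure $\h\,\partial_\bn u_f\,ds$ on $\partial D$. Then $P_0u_f=-\h\psi$, and by \eqref{e:stone}
\begin{equation}\label{e:S}
u_f=Ef-\h G_+\psi=ESf-\h G_-\psi,\qquad Sf:=f-\tfrac i2E^*\psi .
\end{equation}
We use two classical facts \cite{DZ,GSW}. The scattering matrix $S$ is unitary. The cut-off resolvent outside $D$ is $O(\h^{-1})$. In particular the mass of $\psi$ and the local norms of $u_f$ are $O(\h^{-C})\|f\|$.

The lines of direction $\theta$ which meet $D$ are given by $p(\theta)\le b\le p(\theta)+\varpi(\theta)$. The two extreme ones touch $D$ at points $x_0(\theta)$ and $x_1(\theta)$. Define $\sigma(x,\theta)$ and $\tau(x,\theta)$ by
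\[
x=(1-\sigma)x_0+\sigma x_1+\tau\om .
\]
The line through $x$ has $b=p+\varpi\sigma$. Since $\partial_\theta x_0$ and $\partial_\theta x_1$ are parallel to $\om$, we have $\partial_\theta\sigma=\tau/\varpi$. Positivity of the curvature gives
\begin{equation}\label{e:geom}
\tau\asymp\om\cdot\bn\ \text{ and }\ \sigma(1-\sigma)\asymp\tau^2\ \text{ on }\partial D,\qquad
\sigma(1-\sigma)\le C\tau^2\ \text{ outside }D .
\end{equation}
We quantize $\sigma$ by the self-adjoint operator $P=\varpi^{-1/2}(\h D_\theta-p)\varpi^{-1/2}$. Its eigenfunctions are proportional to $\varpi^{1/2}\exp(\frac i\h\int(p+\lambda\varpi)\,d\theta)$. Its eigenvalues $\lambda$ form an arithmetic progression with step $\asymp\h$.

Fix a smooth $\phi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $\alpha=\h^{3/10}$ and
\[
\Pi=\phi\Big(\frac{P(P-1)}{\alpha^2}\Big),\qquad
Q_A=1_{\dist(P,\{0,1\})\le A\alpha^2},\qquad
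Q_A^\hit=1_{A\alpha^2<P<1-A\alpha^2}.
\]
These operators select the lines which miss, graze and hit $D$, respectively. Note that $\h^{2/3}\ll\alpha^2\ll\h^{1/2}$.

Let $H(v)=\max_{x\in D}x\cdot v$, $\om'=\om(\theta')$ and $d=|\om'-\om|$. A ray of direction $\om$ is reflected into the direction $\om'$ at the point $x^*=\nabla H(\om'-\om)$. Writing $\theta'-\theta=2\vartheta^*$ with $\vartheta^*\in(0,\pi)$, we have $\om'-\om=2\sin\vartheta^*\,\om^\perp(\theta+\vartheta^*)$. So $H(\om'-\om)$ and $x^*$ are smooth up to the boundary of the strip $0<\theta'-\theta<2\pi$. We say that $r(\theta',\theta)$ has \emph{order $m$} if it is supported in $d\ge\alpha$ and $|\partial^kr|\le C_kd^{m-|k|}$ for all $k$. We consider kernels
\begin{equation}\label{e:R}
R(\theta',\theta)=(2\pi\h)^{-1/2}r(\theta',\theta)\,e^{-iH(\om'-\om)/\h},\qquad r\text{ of order }\tfrac12 .
\end{equation}

\begin{prop}\label{p:S}
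In operator norm,
\[
S=\Pi+R+K+O(\h^{1/2}).
\]
Here $R$ has the form \eqref{e:R}. On each fixed region $d\ge\delta$, its amplitude is a classical symbol with leading term $-\frac12e^{i\pi/4}(\rho(x^*)d)^{1/2}$. The operator $K$ satisfies $K=Q_AKQ_A$ for some constant $A$, and $\|K\|\le C\h^{-1/20}$.
\end{prop}

\subsection{A non-stationary phase lemma}

\begin{lem}\label{l:NSP}
Let $F=ae^{i\Theta/\h}$ be a function on $S^1$, with $\partial_\theta\Theta=p+\varpi s$. Assume that $s$ and all its derivatives are bounded on $\supp a$, and that $|\partial_\theta^ka|\le C_k\h^{-C}\alpha^{-k}$. If $I\subset\R$ satisfies
\[
\dist(s,I)\ge c\,(\alpha^2+|\partial_\theta s|^2)\quad\text{on }\supp a,
\]
then $\|1_I(P)F\|=O(\h^\infty)$.
\end{lem}

\begin{proof}
Pair $F$ with the eigenfunction of eigenvalue $\lambda\in I$. The phase has derivative $g=\varpi(s-\lambda)$, and the hypothesis gives $|\partial_\theta^kg|\le C_k\alpha^{-k}|g|$. Each integration by parts gains $\h/(\alpha|g|)\le C\h^{1/10}(1+|\lambda|)^{-1}$. Now sum over $\lambda$.
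\end{proof}

The lemma applies to $\Theta=-x\cdot\om$, for $x$ in a bounded set, with $s=\sigma$ and $|\partial_\theta s|\asymp|\tau|$. It also applies to the kernels of $R$ and $R^*$ as functions of their first variable. In that case $s=\sigma(x^*,\cdot)$, so that $s(1-s)\asymp d^2$ and $\partial s=O(d)$. Hence for each $A$ there is $A'$ such that, modulo $O(\h^\infty)$,
\begin{equation}\label{e:Rloc}
\begin{aligned}
R&=Q_A^\hit RQ_A^\hit&&\text{if }d\ge A'\alpha\text{ on }\supp r,\\
R&=Q_{A'}RQ_{A'}&&\text{if }d\le A\alpha\text{ on }\supp r .
\end{aligned}
\end{equation}

\subsection{Proof of Proposition \ref{p:S}}
Let $\|f\|=1$. We choose constants $A_0\ll A_1\ll A_2$ in turn.

\emph{Step 1: lines which miss $D$.} By \eqref{e:S}, \eqref{e:geom} and Lemma \ref{l:NSP},
\begin{equation}\label{e:miss}
1_{\dist(P,[0,1])\ge\alpha^2}\,(Sf-f)=O(\h^\infty).
\end{equation}

\emph{Step 2: the illuminated side.} Put $a_-=\phi(-\tau/\alpha)$. We claim that
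\begin{equation}\label{e:extinct}
Q_{A_0}^\hit\big(f-\tfrac i2E^*_{a_-}\psi\big)=O(\h).
\end{equation}
Choose $\tau_0$ with $|\tau|<\tau_0$ on $D$, and $\eta\in C_c^\infty(\R)$ equal to $1$ near $[0,1]$. The amplitude $a=\eta(\sigma)\,\phi(\tau+\tau_0+2)\,a_-$ has compact support, and equals $a_-$ on $\partial D$. Integrating the equation $P_0u_f=-\h\psi$ by parts gives
\[
-\h E^*_{a_-}\psi=E^*_{\tilde a}u_f,\qquad\tilde a=2i\h\,\om\cdot\nabla_xa-\h^2\Delta_xa .
\]
Apply $Q^\hit_{A_0}$. The terms in which $\eta$ is differentiated are negligible by Lemma \ref{l:NSP}. So are those in which $a_-$ is differentiated. Indeed $u_f=0$ in $D$, while $x\notin D$ and $|\tau|\le2\alpha$ imply $\sigma(1-\sigma)\le C\alpha^2$. The remaining terms are supported in $\tau\le-\tau_0$, where backward rays miss $D$. There we may replace $u_f$ by $Ef$, and we obtain $2i\h\,\eta(P)f+O(\h^2)$. This proves \eqref{e:extinct}.

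\emph{Step 3: reflection.} Put $a_+=\phi(2\,\om\cdot\bn/(A_1\alpha))$ on $\partial D$. We construct $r$, supported in $d\ge A_1\alpha$, such that
\begin{equation}\label{e:reflect}
RE^*_{a_-}\psi=-E^*_{a_+}\psi+O(\h).
\end{equation}
For $x\in\partial D$, let $\Psi=H(\om'-\om)-x\cdot(\om'-\om)$. It suffices to have, uniformly in $(x,\theta')$ and for a large fixed $N$,
\begin{equation}\label{e:I}
(2\pi\h)^{-1/2}\int e^{-i\Psi/\h}r(\theta',\theta)a_-(x,\theta)\,d\theta=-a_+(x,\theta')+O(\h^N).
\end{equation}
On $\supp a_-$ write $\bn(x)=\om^\perp(\theta+\vartheta)$ with $\vartheta\in(0,\pi)$. Put $y=\vartheta^*-\vartheta$, so that $\partial_\theta y=\frac12$. Let $\rho(t)$ be the radius of curvature at the point with normal $\om^\perp(t)$. Then
\[
\partial_\theta\Psi=-(x^*-x)\cdot\om^\perp=\int_\vartheta^{\vartheta^*}\rho(\theta+t)\sin t\,dt=y\,g,
\]
where $g\asymp d+|y|$, and $g$ has bounded derivatives.

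Split the integral with a cutoff in $y/d$, and let $c$ be small. Where $|y|\ge cd/2$, both $|y|$ and $g$ are $\gtrsim\alpha$. Each integration by parts then gains $\h/\alpha^3$, so this part is $O(\h^\infty)$.

Where $|y|\le cd$, we have $\sin\vartheta\asymp d$, hence $a_-=1$ if $A_1$ is large. There we also have $d_0:=2\,\om'\cdot\bn(x)=2\sin(\vartheta^*+y)\asymp d$. In the variable $y/d_0$, the phase $\Psi/d_0^3$ is uniformly smooth. Its only critical point is $y=0$, which is uniformly nondegenerate. At this point $d=d_0$, $\Psi=0$ and $\partial_\theta^2\Psi=\rho d/4$. Stationary phase with the parameter $d_0^3/\h\gtrsim\h^{-1/10}$ gives the uniform expansion
\[
\sum_{k\ge0}\h^k(\mathcal L_kr)|_{y=0},\qquad\mathcal L_0=2e^{-i\pi/4}(\rho d)^{-1/2}.
\]
Here $\mathcal L_k$ is a differential operator in $\theta$ which lowers the order by $3k+\frac12$. At the critical point $x=x^*(\theta',\theta)$, so the terms are functions of $(\theta',\theta)$, and $a_+(x,\theta')=\phi(d/(A_1\alpha))$. We therefore take $r=\sum\h^kr_k$ with
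\[
\mathcal L_0r_0=-\phi(d/(A_1\alpha)),\qquad\mathcal L_0r_k=-\sum_{1\le i\le k}\mathcal L_ir_{k-i}.
\]
Then $r_k$ has order $\frac12-3k$, and finitely many terms give \eqref{e:I}.

Since $\|R\|\le C\h^{-1/2}$, the relations \eqref{e:Rloc}, \eqref{e:extinct} and \eqref{e:reflect} give $Rf=-\frac i2E^*_{a_+}\psi+O(\h^{1/2})$. Thus
\[
Sf-Rf=\big(f-\tfrac i2E^*_{a_-}\psi\big)-\tfrac i2E^*_{1-a_--a_+}\psi+O(\h^{1/2}).
\]
The amplitude $1-a_--a_+$ is supported in $|\tau|\le CA_1\alpha$, so its term is negligible after applying $Q^\hit_{A_2}$. Let $Q=Q_{A_2}$. With \eqref{e:miss} and \eqref{e:Rloc}, we conclude that
\begin{equation}\label{e:left}
(1-Q)(S-\Pi-R)=O(\h^{1/2}).
\end{equation}

\emph{Step 4: time reversal.} Let $\mathcal Jf(\theta)=\overline{f(\theta+\pi)}$. Conjugating \eqref{e:S} gives $S\mathcal JS=\mathcal J$, and one checks that $\mathcal JP\mathcal J=1-P$. So the map $Y\mapsto\mathcal JY^*\mathcal J$, which reverses products, fixes $S$, $\Pi$ and $Q$. It sends $R$ to another operator $\tilde R$ of the form \eqref{e:R}. Hence $(S-\Pi-\tilde R)(1-Q)=O(\h^{1/2})$. Together with \eqref{e:left}, this gives
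\[
S-\Pi-R=-QR+Q\tilde R(1-Q)+Q(S-\Pi)Q+O(\h^{1/2}).
\]
By the first line of \eqref{e:Rloc}, we may truncate both amplitudes on the right to $d\le C\alpha$. The truncated operators have norm $O(\h^{-1/2}\alpha^{3/2})=O(\h^{-1/20})$ by Schur's test. By the second line of \eqref{e:Rloc}, multiplying them by $Q_A$ changes them by $O(\h^\infty)$ when $A$ is large. Finally $\|S-\Pi\|\le2$. This defines $K$.\qed

\subsection{Action on wave packets}
For $0<\delta\le2$, write $R=R^\delta+R_\delta$, where $R^\delta$ has amplitude $\phi(d/\delta)r$. Thus $R_2=R$. The mixed derivative of the phase in \eqref{e:R} has modulus $\rho d/4$. So $R^\delta$ is a Fourier integral operator associated with the reflection on $D$, and its principal symbol has modulus at most $1$. Let $\Lambda_D\subset\LL^2$ be the graph of this reflection. Let $\cG_D\subset\LL$ be the set of lines tangent to $D$. Put $e(z)=1$ if $z$ misses $D$, and $e(z)=0$ otherwise.

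\begin{lem}\label{l:packets}
Let $\varphi,\varphi'$ be packets at points $z,z'$ of a compact set. For all $N$, uniformly in $\delta$,
\begin{align}
|\la R_\delta\varphi,\varphi'\ra|&\le C_N\delta^{1/2}[z,z']_{\Lambda_D}^{-N},\label{e:Rdelta}\\
|\la K\varphi,\varphi'\ra|&\le C_N\h^{1/20}[z,z']_{\cG_D\times\cG_D}^{-N},\label{e:K}\\
\|(\Pi-e(z))\varphi\|&\le C_N[z]_{\cG_D}^{-N}.\label{e:Pi}
\end{align}
The operator $\Pi$ does not enlarge wave front sets. If $z_\h\to z$, then along a subsequence $\mathsf Z_{z_\h}\Pi\,\mathsf Z_{z_\h}^*$ converges strongly. If $[z_\h]_{\cG_D}\to\infty$, the limit is $\lim e(z_\h)$. Otherwise it is the spectral projector associated with the half-plane which is the limit of $\h^{-1/2}(\{e=1\}-z_\h)$.
\end{lem}

\begin{proof}
In the variables $x,x'$ of the two packets, $\la R_\delta\varphi,\varphi'\ra$ is an oscillatory integral with a bounded prefactor. Since $\sqrt\h\ll\alpha$, its amplitude is $O(\delta^{1/2})$ in the Schwartz space. Its phase $\Theta$ has bounded derivatives of order $\ge2$, and $[z,z']_{\Lambda_D}\le C(1+|x|+|x'|+|\nabla\Theta|)$. Integrating by parts with $(1+|\nabla\Theta|^2)^{-1}(1-i\nabla\Theta\cdot\nabla)$ gives \eqref{e:Rdelta}.

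In the same way, the coefficient of $\varphi$ on the normalized eigenfunction of $P$ with eigenvalue $\lambda$ is $O(\h^{1/4}(1+\h^{-1/2}|\lambda-\sigma(z)|)^{-N})$. This gives \eqref{e:Pi}. As $Q_A$ has rank $O(\alpha^2/\h)$, it also gives $\|Q_A\varphi\|\le C_N\h^{1/20}[z]_{\cG_D}^{-N}$, hence \eqref{e:K}.

Finally, a change of variable and a phase factor turn $P$ into $\h D_\theta$ plus a constant. They turn $\Pi$ into a Fourier multiplier varying on the scale $\alpha^2$. The remaining claims follow, since $\h/\alpha^2=\h^{2/5}$ and $\alpha^2/\sqrt\h=\h^{1/10}$.
\end{proof}

\section{The quantum collision map}\label{s:transfer}

\subsection{Construction}
Let $\cH$ be the space of families $(f_j)$ in $L^2(S^1)$, indexed by the stations, such that $f_{j+\gamma}=e^{-i\gamma\cdot\om/\h}f_j$ for $\gamma\in\Gamma$. Its Hilbert norm is obtained by summing over representatives modulo $\Gamma$. All choices below are made for representatives and transported by $\Gamma$. This applies to quantizations, to the states $\varphi_z$ at a station, and to the distance between lines at a station. For a transparent station we set $S_j=\Pi_j=I$ and $R_j=K_j=0$.

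Choose smooth $\beta_j,\tilde\beta_j:\LL\to[0,1]$, compactly supported in the set of lines meeting $V_j$. We require that $\beta_j=1$ on the lines passing within $\eps_0/2$ of $D_j$, that $(1-\beta_j^2)^{1/2}$ be smooth, and that $\tilde\beta_j=1$ on $\supp\beta_j$. If $z$ meets $V_j$ and later $V_k$, let
\[
\pi_{jk}(z)=\prod_i(1-\beta_i(z)^2)^{1/2},
\]
where $i$ runs over the stations such that $z$ meets $V_i$ in between. Otherwise let $\pi_{jk}(z)=0$. Define the smooth symbols
\[
a_{jk}=\beta_j\tilde\beta_k\pi_{jk},\qquad b_{jk}=\tilde\beta_j\beta_k\pi_{jk},\qquad t_{jk}=a_{jk}b_{jk}=\beta_j\beta_k\pi_{jk}^2 .
\]
One may think that station $j$ records a passing ray with probability $\beta_j^2$. By \S\ref{s:stations}, only finitely many pairs $(j,k)$ modulo $\Gamma$ occur. On lines meeting $V_j$, respectively $V_k$, telescoping gives
\begin{equation}\label{e:renewal}
\sum_k\beta_k^2\pi_{jk}^2=1,\qquad\text{respectively}\qquad\sum_j\beta_j^2\pi_{jk}^2=1 .
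\end{equation}

A line $z$ in $\cK_{jk}=\supp a_{jk}\cap\supp b_{jk}$ goes from $V_j$ to $V_k$, and meets no obstacle in between. Let $I_{jk}(z)$ be its segment from station $j$ to station $k$, with endpoints chosen as follows. At a transparent station $i$, take the midpoint of $z\cap V_i$. At an obstacle, take the point of $z$ closest to $D_i$. If $z$ crosses $D_i$, this means the entry point on arrival and the exit point on departure. The endpoints are continuous in $z$.

Given $q$ and $\eps$, choose real $q_{jk}\in C_c^\infty(\LL)$ with $|q_{jk}(z)-\int_{I_{jk}(z)}q|\le\eps$ on $\cK_{jk}$. For $\zeta\in\mathbb C$, define $T_\zeta:\cH\to\cH$ by
\begin{equation}\label{e:T}
(T_\zeta f)_k=\sum_jF_{jk}\,(\Pi_j+R_j+K_j)f_j,\qquad F_{jk}=\Op(a_{jk})\,e^{\zeta\Op(q_{jk})}\Op(b_{jk}).
\end{equation}
The operator $F_{jk}$ is pseudodifferential, with principal symbol $t_{jk}e^{\zeta q_{jk}}$ and wave front set in $\cK_{jk}$. By \eqref{e:renewal}, $\sum_kb_{jk}^2\le1$ and $\sum_ja_{jk}^2\le1$. The Cauchy--Schwarz and sharp G\aa rding inequalities, with Proposition \ref{p:S}, give
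\begin{equation}\label{e:contraction}
\|T_\zeta\|\le(1+C\h^{1/2})\,e^{C|\Re\zeta|}\qquad\text{for all }\zeta\in\mathbb C .
\end{equation}

\subsection{Eigenfunctions as fixed vectors}

\begin{prop}\label{p:fixed}
Let $u$ be a sequence of eigenfunctions with semiclassical measure $\mu$. Along a subsequence, there are bounded $v\in\cH$ such that
\[
T_0v=v+O(\h^{1/2}),\qquad\lim_{\h\to0}\la\partial_\zeta T_\zeta|_{\zeta=0}\,v,v\ra=\int q\,d\mu+O(\eps).
\]
The limit is real, and $v$ does not depend on $q$ or $\eps$.
\end{prop}

\begin{proof}
Lift $u$ to the plane. Let $\eta$ be a cutoff equal to $1$ within $2\eps_0$ of $D_j$, and supported within $3\eps_0$ of it. Then $P_0(\eta u)=g-\h\psi_u$. Here $g=[P_0,\eta]u$ is $O(\h)$ in $L^2$, and $\psi_u$ is a measure on $\partial D_j$, which vanishes if $j$ is transparent. Hence $\eta u=G_+g-\h G_+\psi_u$.

By convexity, no unit vector over $\supp g$ has both its forward and its backward ray meeting $\overline{V_j}$. Split $g=g_1+g_2$ microlocally, so that the backward rays from $\WF(g_1)$ and the forward rays from $\WF(g_2)$ miss $\overline{V_j}$. By \eqref{e:stone}, $G_+g=Ef_j+O(\h^\infty)$ near $\overline{V_j}$, where $f_j=\frac i{2\h}E^*g_1$ is bounded. If $j$ is transparent, then $u=Ef_j+O(\h^\infty)$ in $V_j$. If $j$ is an obstacle, then $-\h G_+\psi_u$ is the outgoing solution with boundary value $-Ef_j+O(\h^\infty)$. So $u=u_{f_j}+O(\h^\infty)$ in $V_j$.

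By \eqref{e:S} and propagation of singularities, $u=ES_jf_j$ microlocally along the free flights leaving $j$. Likewise $u=Ef_k$ along the free flights arriving at $k$. Therefore $S_jf_j=f_k$ microlocally near $\cK_{jk}$.

Set $v_j=\Op(\beta_j)f_j$. The operator $\Pi_j+R_j+K_j-I$ is microlocalized on both sides to the lines meeting $D_j$, near which $\beta_j=1$. So it commutes with $\Op(\beta_j)$ modulo $O(\h^\infty)$. Using \eqref{e:renewal}, we obtain
\[
(T_0v)_k=\sum_j\Op(t_{jk}\beta_j)f_k+O(\h^{1/2})=v_k+O(\h^{1/2}).
\]
Pass to a subsequence along which each $f_k$ has a defect measure $\nu_k$. The same computation shows that the limit in the statement equals
\[
\sum_{(j,k)\bmod\Gamma}\int q_{jk}\,\beta_j^2\beta_k^2\pi_{jk}^2\,d\nu_k .
\]
Replace $q_{jk}$ by $\int_{I_{jk}}q$, at the cost $O(\eps)$. On the open segments $I_{jk}(z)$ we have $\mu=\nu_k\otimes dt$. A point of a free flight, other than an endpoint of these segments, belongs to $I_{jk}$ when $j$ lies behind it and $k$ ahead of it. Telescoping in $j$ and in $k$ shows that the weights $\beta_j^2\beta_k^2\pi_{jk}^2$ of these pairs add up to $1$. The endpoints and the boundary are $\mu$-null, so the sum becomes $\int q\,d\mu$.
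\end{proof}

\section{The almost orthogonality argument}\label{s:ortho}

We now prove Theorem \ref{t:disp}. Fix $\zeta$ with $\Re\zeta=1$. We will show that a fixed power $T_\zeta^L$ contracts a suitable norm. Constants $C,c$ may depend on $q$, $\eps$ and $\zeta$, but not on $L$, $\delta$, $N$ or $\h$. Constants $C_N$ may also depend on $N$.

\subsection{A Schur test along chains}
Cover $\supp\beta_j$ by finitely many open sets $U_0$, each relatively compact in a small open set $U$ of lines meeting $V_j$. We call $U$ a \emph{cell}. If the cells are small, we can choose $x_U\in\R^2$ with the following property. The orthogonal projection of $x_U$ on any $z\in U$ precedes the entry point of $z$ into $V_j$ by a distance between $\eps_0$ and $3\eps_0$. We call this projection the \emph{marked point} of $z$. On $U$ we use the coordinates $(\theta,b_U)$, where $b_U=b+x_U\cdot\om^\perp$. The marked point is then $x=x_U-b_U\om^\perp$.

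In this section $\Delta$ denotes a difference between two lines or two paths. For two lines in $U$, with their marked points,
\begin{equation}\label{e:Q}
\cQ:=\Delta x\cdot\Delta\om=-\Delta b_U\sin\Delta\theta .
\end{equation}
Let $m(\Delta z)$ be the distance from $\Delta z=(\Delta\theta,\Delta b_U)$ to the cone $\{\Delta\theta\,\Delta b_U\ge0\}$. It vanishes exactly when $\cQ\le0$, that is, when the two rays converge. Moreover
\begin{equation}\label{e:Qm}
-|\Delta z|^2\le\cQ\le m(\Delta z)\,|\Delta z| .
\end{equation}

A \emph{chain} is a set $W\subset U_0$, contained in a translate of $\sqrt\h\,\Z^2$, such that $m(\Delta z)=0$ for every pair of its points. It has $O(\h^{-1/2})$ points. For $f\in\cH$ put
\[
\|f\|_*=\max\Big(\sup_{j,W}\sum_{z\in W}|\la f_j,\varphi_z\ra|,\ \h^2\|f\|\Big),
\]
where $W$ runs over the chains at station $j$. Then
\begin{equation}\label{e:equiv}
\h^2\|f\|\le\|f\|_*\le C\h^{-1/2}\|f\| .
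\end{equation}
We also write $\|\cdot\|_*$ for the associated operator norm.

\begin{definition}
Let $A\ge1$. A relation $\Lambda$ between lines $z$ at station $j$ and lines $z'$ at station $k$ is \emph{$A$-monotone} if the following holds. For all cells $U,U'$, the set $\Lambda\cap(U\times U')$ is a union of at most $A$ pieces, and any two points of one piece satisfy
\begin{equation}\label{e:mono}
m(\Delta z)\le A\,m(\Delta z'),\qquad|\Delta z'|\le A\big(|\Delta z|+m(\Delta z')\big).
\end{equation}
\end{definition}

\begin{lem}\label{l:schur}
Let $Y$ be an operator from station $j$ to station $k$, extended to $\cH$ by equivariance. Assume that $\|Y\|\le\h^{-1}$, and that $Y$ is microlocalized on the right in $\supp\beta_j$. Suppose that
\[
|\la Y\varphi_z,\varphi_{z'}\ra|\le\kappa\,[z,z']_\Lambda^{-5}
\]
for $z,z'$ in the cells, where $\Lambda$ is $A$-monotone. Then $\|Y\|_*\le CA^5\kappa+o(1)$ as $\h\to0$.
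\end{lem}

\begin{proof}
In $Yf_j$ we may restrict the integral \eqref{e:resol} to the union of the sets $U_0$, up to $O(\h^\infty)\|f\|_*$. The restricted integral has $L^2$ norm at most $C\h^{-1/2}\|f\|_*$. So $\h^2\|Yf\|=o(1)\|f\|_*$.

Fix a chain $W'\subset U_0'$ at station $k$. The integral over $U_0$, divided by $\h$, is an average of sums over translates of $\sqrt\h\,\Z^2$. Fix one translate. For $r\ge1$, let $\Sigma_r$ be the set of pairs $(z,z')$ such that $z\in U_0$ lies in this lattice, $z'\in W'$, and $[z,z']_\Lambda\le r$. By dyadic summation in $r$, it suffices to prove that
\[
\sum_{(z,z')\in\Sigma_r}|\la f_j,\varphi_z\ra|\le CA^5r^4\|f\|_* .
\]
If $r\ge c\h^{-1/2}$, this follows by counting all pairs. Otherwise, for $c$ small, each pair lies within $r\sqrt\h$ of one of the $A$ pieces of $\Lambda\cap(U\times U')$. For two pairs near the same piece, \eqref{e:mono} gives
\[
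m(\Delta z)\le CAr\sqrt\h,\qquad|\Delta z'|\le CA(|\Delta z|+r\sqrt\h).
\]
By the second inequality, each $z$ occurs at most $CA^2r^2$ times. Now split the lattice into classes modulo $n\sqrt\h\,\Z^2$, where $n$ is an integer just above $CAr$. Within one class, $m(\Delta z)$ is either zero or at least $n\sqrt\h$. By the first inequality, the points $z$ which occur in one class form a chain. There are $n^2$ classes, and the claim follows.
\end{proof}

\subsection{Monotonicity of reflected and diffracted rays}
A \emph{route} is a list $w=(j;k_1,\dots,k_n;j')$, where $j,j'$ are stations and the $k_i$ are obstacles. We allow $n=0$, and also $k_1=j$. A line $z$ \emph{follows} $w$ if, starting from its entry into $V_j$, it can be reflected on $D_{k_1},\dots,D_{k_n}$ in turn, and afterwards enters $V_{j'}$. All other obstacles are ignored here. These lines form an open set $\cO_w$, and the last line of the path is $\kappa_wz$ for a canonical transformation $\kappa_w$. Let $\cG_w\subset\cO_w$ be the set of lines whose path, up to its final entry into $V_{j'}$, is tangent to some obstacle. Put
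\[
\Lambda_w=\gr\kappa_w\ \cup\ (\cG_w\times\kappa_w\cG_w).
\]

\begin{lem}\label{l:mono}
If the paths following $w$ have length at most $CL$, then $\Lambda_w$ is $CL^C$-monotone. For a pair $(j,k)$ occurring in \eqref{e:T}, with $j$ an obstacle, the set of $(z,z')\in\cG_{D_j}\times\cG_{D_j}$ such that $z'$ goes on to enter $V_k$ is $C$-monotone.
\end{lem}

\begin{proof}
Compare two paths with the same reflections, running between their marked points. A tilde refers to the second path. Along the $i$-th flight, of lengths $l_i$ and $\tilde l_i$, the quantity $\Delta x\cdot\Delta\om$ increases by
\[
(l_i\om_i-\tilde l_i\tilde\om_i)\cdot\Delta\om_i=\tfrac12(l_i+\tilde l_i)|\Delta\om_i|^2\ge\eps_0|\Delta\om_i|^2 .
\]
At a reflection the velocities jump by $\lambda\bn$ and $\tilde\lambda\tilde\bn$, with $\lambda,\tilde\lambda>0$. The quantity then increases by $\lambda(x-\tilde x)\cdot\bn+\tilde\lambda(\tilde x-x)\cdot\tilde\bn$, which is nonnegative by convexity. So the initial and final values of \eqref{e:Q} satisfy
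\begin{equation}\label{e:increase}
\cQ'\ge\cQ+\eps_0\sum_i|\Delta\om_i|^2 .
\end{equation}

Suppose that $n=0$. Then $\Delta\theta'=\Delta\theta$, so $\cQ'\ge\cQ$ gives $m(\Delta z)\le m(\Delta z')$. Also $|\Delta z'|\le CL|\Delta z|$. Thus \eqref{e:mono} holds on the graph.

Suppose that $n\ge1$. Split the graph into four pieces, according to whether the first and the last reflection have $\vartheta^*\le\pi/2$ or not. On each piece, these two reflection points are Lipschitz functions of the adjacent directions. Hence \eqref{e:increase} gives
\[
\cQ'\ge\cQ+A^{-1}(|\Delta z|^2+|\Delta z'|^2),\qquad A=CL^2 .
\]
By \eqref{e:Qm}, $A^{-1}|\Delta z'|^2\le m(\Delta z')|\Delta z'|+|\Delta z|^2$. This yields the second inequality of \eqref{e:mono}. If $m(\Delta z)>0$, then $\cQ>0$. In that case $|\Delta z|^2+|\Delta z'|^2\le A\,m(\Delta z')|\Delta z'|$, which yields the first.

For the product, split $\cG_w$ into $CL^3$ pieces. We fix the tangent obstacle, the flight on which it is touched, the side on which it lies, and a short arc containing the tangent direction. We also fix the half of $(0,\pi)$ containing the last reflection angle. For two paths in one piece, $\Delta x\cdot\Delta\om=O(|\Delta\om|^3)$ at the points of tangency. Since the arc is short, this is at most $\frac12\eps_0|\Delta\om|^2$ in absolute value.

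Apply \eqref{e:increase} to the parts of the paths before the tangency. We find $\cQ\le0$, that is, $m(\Delta z)=0$. Apply it to the parts after the tangency. We find $\cQ'\ge A^{-1}|\Delta z'|^2$, hence $|\Delta z'|\le A\,m(\Delta z')$. So \eqref{e:mono} holds on the product of any piece with the image of any other piece. The two factors were treated separately, so the last assertion of the lemma follows as well.
\end{proof}

\subsection{Diffraction by many knife edges}

\begin{lem}\label{l:knife}
Let $M_0,\dots,M_n\in SL_2(\R)$ have nonnegative entries, and upper right entries $B_i>0$. Let $B$ be the upper right entry of $M_n\cdots M_0$. Let each $I_i$ be one of the half-lines $\R_\pm$. Then
\[
\big\|\widehat M_n1_{I_n}\widehat M_{n-1}\cdots1_{I_1}\widehat M_0\big\|_{L^1\to L^\infty}\le C(n+1)^2B^{-1/2},
\]
where $C$ is absolute.
\end{lem}

\begin{proof}
We bound the kernel at $(y_{n+1},y_0)$. Let $I_0$ and $I_{n+1}$ be the half-lines containing $y_0$ and $y_{n+1}$. Starting from $i=1$, and as long as $I_i=I_0$, write $1_{I_i}=1-1_{-I_0}$ and continue with the first of the two terms. This gives at most $n+1$ terms. In each of them the first remaining cutoff, if any, is $1_{-I_0}$. Do the same from the other end with $I_{n+1}$, leaving that first cutoff untouched. After merging matrices, we have at most $(n+1)^2$ operators of the original form, with the same total matrix. So it suffices to prove the bound $CB^{-1/2}$ when $n\le1$, and when $n\ge2$, $I_1=-I_0$ and $I_n=-I_{n+1}$.

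For $M=\left(\begin{smallmatrix}a&B\\ *&a'\end{smallmatrix}\right)$, the kernel of $\widehat M$ is $(2\pi B)^{-1/2}\exp(i(ay^2-2yy'+a'y'^2)/2B)$, up to a constant phase. Insert a factor $e^{-\eta y^2}$ next to each cutoff, and let $\eta\downarrow0$ at the end. The modulus of our kernel is then
\[
\prod_{i=0}^n(2\pi B_i)^{-1/2}\Big|\int_{I_1\times\dots\times I_n}e^{i(\frac12\mathsf Hy\cdot y+\ell(y))-\eta|y|^2}dy\Big|,\qquad\ell(y)=-\frac{y_0y_1}{B_0}-\frac{y_ny_{n+1}}{B_n}.
\]
Here $\mathsf H$ is a symmetric tridiagonal matrix. Eliminating $y_1,y_2,\dots$ in turn, we see that its $k$-th leading minor is the upper right entry of $M_k\cdots M_0$, divided by $B_0\cdots B_k$. So $\mathsf H$ is positive definite, and $\det\mathsf H=B/\prod B_i$.

For $n=0$ there is nothing to prove. For $n=1$ we have a Fresnel integral, bounded by $C\mathsf H^{-1/2}$. In the remaining case, $\ell\ge0$ on the domain of integration, which is a cone. Rotate the radial variable by $e^{i\pi/4}$. The modulus of the integrand becomes at most $e^{-\mathsf Hy\cdot y/2}$, so the integral is at most $(2\pi)^{n/2}(\det\mathsf H)^{-1/2}$. This gives the bound $(2\pi B)^{-1/2}$.
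\end{proof}

\subsection{Decomposition of $T_\zeta^L$}
Fix $L$ and $\delta$. Expand $T_\zeta^L$, writing $\Pi+R^\delta+(R_\delta+K)$ at each obstacle. A \emph{word} $\bj$ is a sequence of stations $j_0,\dots,j_L$, modulo $\Gamma$, with a choice of $\Pi$ or $R^\delta$ at each obstacle $j_i$, $i<L$. Let $T_\bj$ be the corresponding term. At most $C^L$ words occur. The route of a word consists of $j_0$, the obstacles at which $R^\delta$ is chosen, and $j_L$. Let $T_w$ be the sum of the $T_\bj$ with route $w$.

Let $\cU_\bj$ be the product $T_\bj$ with all factors $\Pi$ omitted. It is a Fourier integral operator associated with $\kappa_w$. Its principal symbol has modulus at most
\[
a_\bj(z)=\prod_{i<L}t_{j_ij_{i+1}}e^{q_{j_ij_{i+1}}}\le C^L,
\]
each factor being evaluated on the corresponding line of the path. Both $\cU_\bj$ and $T_\bj$ are microlocalized on the graph of $\kappa_w$, over the compact set of lines whose successive flights lie in the sets $\cK_{j_ij_{i+1}}$ and whose reflections have $d\ge\delta$. Below we only need to consider $z$ near this compact set, and $z'$ near its image.

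\begin{prop}\label{p:loc}
For $\h$ small enough in terms of $N$, $L$ and $\delta$,
\[
|\la T_w\varphi_z,\varphi_{z'}\ra|\le C_NC^L[z,z']_{\Lambda_w}^{-N}.
\]
\end{prop}

\begin{proof}
It suffices to treat one word. Consider an obstacle $j_i$ at which $\Pi$ is chosen. Let $\cU_i$ be the part of $\cU_\bj$ acting before it, and $z_i$ the line of the path at this stage. Let $\cG_i\subset\cG_w$ be the curve of those $z$ for which $z_i$ is tangent to $D_{j_i}$. We claim that
\begin{equation}\label{e:two}
\begin{aligned}
|\la\cU_\bj\varphi_z,\varphi_{z'}\ra|&\le C_NC^L[z,z']_{\gr\kappa_w}^{-N},\\
\|(\Pi_{j_i}-e(z_i))\,\cU_i\varphi_z\|&\le C_NC^L[z]_{\cG_i}^{-N}.
\end{aligned}
\end{equation}
Since $\cU_\bj\varphi_z$ and $\cU_i\varphi_z$ are packets, and by \eqref{e:Pi}, both bounds hold with exponent $N+1$ and some constant $C'$ depending on $N,L,\delta$. So they hold as stated when the bracket exceeds $C'$.

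If one of them failed along a sequence $\h\to0$, the bracket would thus be bounded. We may assume that it tends to $1+s$. Pass to the limit by \eqref{e:blowup} and Lemma \ref{l:packets}. In the first case, the limit is at most $C^Le^{-s^2/2}$ by \eqref{e:gauss}. In the second, it is at most $C^L$ times the norm of the projection of $\mathsf g$ associated with a half-plane at distance $s$ from the origin. By rotation invariance of $\mathsf g$, this norm is $\|1_{x>s}\mathsf g\|\le e^{-s^2/2}$. For suitable $C_N$ we reach a contradiction, which proves \eqref{e:two}.

Now replace the factors $\Pi_{j_i}$ by the numbers $e(z_i)$, one at a time, starting with the earliest. For small $\h$, each factor of $T_\bj$ has $L^2$ norm at most $C$. So
\[
\Big\|T_\bj\varphi_z-\prod_ie(z_i)\,\cU_\bj\varphi_z\Big\|\le C_NC^L[z]_{\cG_w}^{-N}.
\]
The same argument applies to $T_\bj^*\varphi_{z'}$. Therefore
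\[
|\la T_\bj\varphi_z,\varphi_{z'}\ra|\le|\la\cU_\bj\varphi_z,\varphi_{z'}\ra|+C_NC^L\min\big([z]_{\cG_w}^{-N},[z']_{\kappa_w\cG_w}^{-N}\big),
\]
and the proposition follows.
\end{proof}

Consider the billiard trajectories $\gamma$ with route $w$ which run between marked points and have length at least $\eps_0L$. Let $c_w$ be the supremum of $e^{\eps L}e^{\int_\gamma q}J(\gamma)^{-1/2}$ over them. An itinerary corresponds to a bounded number of routes. So if $q$ has negative pressure, and $\eps$ is small in terms of $q$, then
\begin{equation}\label{e:sumc}
\sum_wc_w\le Ce^{-cL}.
\end{equation}

\begin{prop}\label{p:size}
We have $\displaystyle\limsup_{\h\to0}\ \sup_{z,z'}|\la T_w\varphi_z,\varphi_{z'}\ra|\le CL^2c_w$.
\end{prop}

\begin{proof}
Take sequences $z_\h\to z$ and $z_\h'$. We pass to subsequences freely. Fix a word $\bj$ with route $w$. By \eqref{e:blowup} and Lemma \ref{l:packets}, $\mathsf Z_{\kappa_wz_\h}T_\bj\mathsf Z_{z_\h}^*$ converges strongly. The limit is a number of modulus at most $a_\bj(z)$, times a product of metaplectic operators and half-plane projectors.

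Suppose that the limit is not zero. Then the path of $z$ crosses the interior of no obstacle, since otherwise a factor $t_{jk}$ or the limit of a factor $\Pi$ would vanish. So it is a billiard trajectory $\gamma$. It visits $L+1$ successive neighbourhoods $V_i$, so its length is at least $\eps_0L$.

Each half-plane comes from a tangency of $\gamma$. There $d\sigma$ is proportional to the transverse Jacobi coordinate $y_i$ at the point of tangency. So the half-plane has the form $\{\pm(y_i+c_i)>0\}$. We claim that one phase space translation removes all the $c_i$. This is clear if there is only one half-plane. If there are two or more, then $z_\h$ lies within $O(\sqrt\h)$ of two curves $\cG_i$ through $z$. These curves are transversal, because the segment between the two tangencies has $B>0$. Hence $(z_\h-z)/\sqrt\h$ is bounded, and we may assume that it converges. Each $c_i$ is the value of the linear form $y_i$ on its limit, which proves the claim.

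Use Jacobi coordinates at the tangencies and at the two marked points. The product is then an operator as in Lemma \ref{l:knife}, with $n\le L$ and $B=B(\gamma)$, composed with translations and possibly with $y\mapsto-y$. By \eqref{e:BJ}, $B(\gamma)\ge\eps_0J(\gamma)$. At the marked points the changes of coordinates are uniformly bounded. They therefore turn translates of $\mathsf g$ into functions of bounded $L^1$ norm. Finally, up to a phase, $\mathsf Z_{\kappa_wz_\h}\varphi_{z_\h'}$ tends weakly to a translate of $\mathsf g$ or to zero. We conclude that
\[
\limsup|\la T_\bj\varphi_{z_\h},\varphi_{z_\h'}\ra|\le CL^2a_\bj(z)J(\gamma)^{-1/2}.
\]

It remains to sum over the words, for the fixed trajectory $\gamma$. The segments $I_{jk}$ of a word fit together along $\gamma$, so $\sum_iq_{j_ij_{i+1}}\le\int_\gamma q+\eps L+C$. A word selects some of the intermediate visits of $\gamma$ to the sets $V_i$, among them all reflections. The product of its factors $t_{jk}$ is at most
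\[
\prod_{\text{selected}}\beta_i^2\prod_{\text{not selected}}(1-\beta_i^2).
\]
These numbers add up to at most $1$.
\end{proof}

\subsection{Norm of $T_\zeta^L$}
Consider first a single step. By \eqref{e:Rdelta}, \eqref{e:K} and Lemmas \ref{l:schur} and \ref{l:mono},
\[
\limsup_{\h\to0}\|F_{jk}(R_{j,\delta}+K_j)\|_*\le C\delta^{1/2},\qquad\limsup_{\h\to0}\|F_{jk}R_j^\delta\|_*\le C .
\]
We have used that $F_{jk}^*\varphi_{z'}$ is a packet, which is negligible unless $z'$ is near $\cK_{jk}$, and that $R^\delta=R_2-R_\delta$. Proposition \ref{p:loc} with $L=1$ gives $\limsup\|F_{jk}\Pi_j\|_*\le C$ in the same way. So the terms of $T_\zeta^L$ containing a factor $R_\delta+K$ contribute at most $C^L\delta^{1/2}$ in the limit.

For the other terms let $N\ge10$. Take the geometric mean of Propositions \ref{p:loc} and \ref{p:size}, with weights $5/N$ and $1-5/N$. Lemmas \ref{l:schur} and \ref{l:mono} give
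\[
\limsup_{\h\to0}\|T_w\|_*\le C_NL^C\,C^{L/N}c_w^{1-5/N}.
\]
There are at most $C^L$ routes. By H\"older's inequality and \eqref{e:sumc},
\[
\limsup_{\h\to0}\|T_\zeta^L\|_*\le C_NL^C\,C^{L/N}e^{-cL/2}+C^L\delta^{1/2}.
\]
Choose $N$ such that $C^{1/N}\le e^{c/4}$. Then choose $L$ large, and finally $\delta$ small. We obtain $\|T_\zeta^L\|_*\le\frac12$ for small $\h$. With \eqref{e:equiv} and \eqref{e:contraction}, this proves Theorem \ref{t:disp}.\qed

\section{From dispersion to entropy}\label{s:entropy}

We compare two statements about functions of negative pressure. The first is quantum, and the second is classical.

\begin{prop}\label{p:quantum}
If $\mu$ is a semiclassical measure and $q$ has negative pressure, then $\int q\,d\mu\le0$.
\end{prop}

\begin{proof}
Suppose that $\int q\,d\mu>0$. Choose $\eps$ so small that Theorem \ref{t:disp} applies and that the limit in Proposition \ref{p:fixed} is positive. Then $\|v\|$ is bounded below. Normalize $v$, and call the new limit $\mathsf m>0$, along a subsequence. Put
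\[
n=\lfloor(\log\h)^2\rfloor,\qquad F(\zeta)=\la T_\zeta^nv,v\ra .
\]
This function is entire, and $\log|F(\zeta)|\le\h^{1/3}+Cn|\Re\zeta|$ by \eqref{e:contraction}. Expanding $\|T_0^*v-v\|^2$ shows that $T_0^*v=v+O(\h^{1/4})$. Hence
\[
F(0)=1+O(\h^{1/3}),\qquad F'(0)=n(\mathsf m+o(1)).
\]
By Cauchy's estimate, $|F''|\le Cn^2$ for $|\zeta|\le1/n$. At $x=n^{-2}$ we therefore have $n\log|F(x)|\to\mathsf m$.

Seen from $x$, the harmonic measure of the strip $0<\Re\zeta<1$ has density
\[
\frac{\sin\pi x}{2(\cosh\pi s+\cos\pi x)}\le Cx\,e^{-\pi|s|}
\]
at the point $1+is$. The function $\log|F|$ is subharmonic and bounded above in the strip. So
\[
n\log|F(x)|\le n\h^{1/3}+C\int_\R e^{-\pi|s|}\,\frac{\log^+|F(1+is)|}{n}\,ds .
\]
The quotient under the integral is uniformly bounded. For each $s$, it is $O(|\log\h|/n)$ as $\h\to0$, by Theorem \ref{t:disp}. Dominated convergence gives $\mathsf m\le0$, a contradiction.
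\end{proof}

Let now $\mu$ be any invariant probability measure. Translate the tiling so that the set of vectors based on its edges is $\mu$-null. Let $\cP_t$ be the finite partition of $X$ according to the itinerary up to time $t$. For integer $t$, it is coarser than $\bigvee_{0\le i<t}\Phi^{-i}\cP_1$. Therefore
\begin{equation}\label{e:hP}
h_\cP(\mu):=\limsup_{t\in\mathbb N,\ t\to\infty}\frac1tH_\mu(\cP_t)\le\min\big(h_{KS}(\mu),\log\#\cP_1\big).
\end{equation}

\begin{prop}\label{p:classical}
If $h_\cP(\mu)<\frac12\chi(\mu)$, then there is a function $q$ of negative pressure with $\int q\,d\mu>0$.
\end{prop}

\begin{proof}
By \eqref{e:chiJ}, there is an integer $t_0$ with $\frac12\int\log J_{t_0}\,d\mu-H_\mu(\cP_{t_0})>2$. Let $\cP(\xi)$ be the atom of $\cP_{t_0}$ containing $\xi$. On the atoms of positive measure, put
\[
g_0(\xi)=\log\mu(\cP(\xi))+\tfrac12\min(\log J_{t_0}(\xi),A_0),
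\]
where $A_0$ is so large that $\int g_0\,d\mu>2$. Choose $A\ge\sup|g_0|$ with $e^{-A}\#\cP_{t_0}\le1$.

By Lusin's theorem, there is a compact set $\mathcal C$, of measure as close to $1$ as we wish, on which $g_0$ is continuous. We may require that, for $\xi\in\mathcal C$, neither $\xi$ nor $\Phi^{t_0}\xi$ is based on an obstacle or on an edge of the tiling. Extend $g_0|_{\mathcal C}$ to a continuous function $g_1:X\to[-A,A]$.

Let $\xi_i\to\xi\in\mathcal C$. The reflections of $\xi$ persist for $\xi_i$, and so do its initial and final tiles. Any further reflection of $\xi_i$ occurs near a tangency of $\xi$. Its angle $\vartheta$ satisfies $\sin\vartheta\to0$, and its time stays away from $t_0$. By \eqref{e:kick}, along a subsequence one of two things happens. Either $J_{t_0}(\xi_i)\to\infty$, or $\cP(\xi_i)=\cP(\xi)$ and $J_{t_0}(\xi_i)\to J_{t_0}(\xi)$. It follows that
\begin{equation}\label{e:atom}
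e^{g(\xi)}J_{t_0}(\xi)^{-1/2}\le2\mu(\cP(\xi))+e^{-A}
\end{equation}
holds for $g=g_1$ in a neighbourhood of $\mathcal C$. Take a continuous $\eta:X\to[0,1]$, supported in this neighbourhood and equal to $1$ on $\mathcal C$. Put $g=\eta g_1-(1-\eta)A$. Then \eqref{e:atom} holds on all of $X$. Moreover $\int g\,d\mu>2$ if $\mu(\mathcal C)$ is close enough to $1$. The right side of \eqref{e:atom}, summed over the atoms, is at most $3$.

Set $q=(g-2)/t_0$, so that $\int q\,d\mu>0$. Let $\gamma$ start at $\xi$ and have length in $[t,t+1]$, with $t$ large. Put $n=\lfloor t/t_0\rfloor-1$. By averaging, there is $s\in[0,t_0]$ such that
\[
\int_\gamma q\le C+\sum_{i<n}\big(g(\Phi^{s+it_0}\xi)-2\big).
\]
By \eqref{e:super} and \eqref{e:atom},
\[
e^{\int_\gamma q}J(\gamma)^{-1/2}\le Ce^{-2n}\prod_{i<n}\big(2\mu(\cP(\Phi^{s+it_0}\xi))+e^{-A}\big).
\]
These $n$ atoms determine the itinerary of $\gamma$, up to a bounded number of choices at the two ends. Choosing a nearly maximizing $\gamma$ for each itinerary, we find $Z_t(q)\le C(3e^{-2})^n$. So $q$ has negative pressure.
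\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Propositions \ref{p:quantum} and \ref{p:classical}, a semiclassical measure satisfies $\frac12\chi(\mu)\le h_\cP(\mu)$. Both assertions now follow from \eqref{e:hP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:positive}]
By \eqref{e:super} and \eqref{e:kick}, a segment with $n$ reflections has $J\ge(1+2l_{\min}/\rho_{\max})^{n-1}$. The inequality follows from \eqref{e:chiJ} and Theorem \ref{t:main}. If $\fr(\mu)=0$, then almost no trajectory has a reflection. If every line meets the interior of an obstacle, then by compactness the time between two reflections is bounded, so $\fr(\mu)$ is bounded below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:scar}]
Otherwise there are normalized eigenfunctions $u_n$ having mass less than $1/n$ outside the $1/n$-neighbourhood of $Y$. Their eigenvalues tend to infinity, because eigenspaces are finite-dimensional and $Y$ has zero area. A semiclassical measure $\mu$ of this sequence is carried by trajectories which stay in $Y$. Such a trajectory overlaps one of the finitely many segments of $Y$. So it is one of the given periodic trajectories, possibly reversed. Thus $h_{KS}(\mu)=0$ and $\fr(\mu)>0$, contrary to Corollary \ref{c:positive}.
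\end{proof}

\end{document}
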